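\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\setlist[enumerate]{label=(\alph*),itemsep=0pt,topsep=2pt}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\LL}{\mathsf L}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Linear Equations, Consistency, and Graph Isomorphism:\\ A Square-Root Upper Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

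\begin{abstract}
The standard hierarchies of combinatorial and algebraic tests for graph
isomorphism need a level that is linear in the number $n$ of vertices.
Berkholz and Grohe proved this for linear Diophantine equations and for the
polynomial calculus over prime fields. We show that the linear barrier
disappears when linear equations are used to prune partial isomorphisms.
Level $O(\sqrt n\log^6 n)$ of the resulting test, and hence of
\'O~Conghaile's cohomological Weisfeiler--Leman algorithm, decides
isomorphism of all $n$-vertex graphs. The test combines Weisfeiler--Leman
refinement with Gaussian elimination modulo primes. It performs no group
computations and runs in time $\exp(O(\sqrt n\log^7 n))$.

For structures of fixed arity with colour classes of size at most $d$, we
show that level $O(d\log^3 d)$ suffices. The proof rests on a
Nullstellensatz degree bound for cosets of $p$-groups and on a local change
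of coordinates that reduces an arbitrary permutation group to $p$-groups.
\end{abstract}

\section{Introduction}

Can graph isomorphism be decided efficiently by a generic method, one that
writes down the obvious equations and reasons about them locally? Such
methods come in hierarchies whose $k$th level deals with partial
isomorphisms of size $k$ and takes time $n^{O(k)}$. A long line of work has
shown that the standard hierarchies need $k=\Omega(n)$, which is no real
improvement on exhaustive search. Cai, F\"urer, and Immerman~\cite{CFI}
proved this for the Weisfeiler--Leman (WL) algorithm, and their graphs also
defeat linear and semidefinite programming~\cite{AM,OWWZ}. Berkholz and
Grohe~\cite{BG15,BG17} proved linear lower bounds for Gr\"obner bases over
prime fields and for the test that solves the Sherali--Adams equations over
the integers.

The last two methods can solve linear equations modulo $2$ and modulo $3$.
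The hard instances of~\cite{BG17} hide a disjunction between such systems,
so that reasoning at one prime has to benefit from what was learnt at the
other. There is a natural way to let this happen. We keep a set of candidate
partial isomorphisms, delete a candidate if the equations have no solution
that selects it, and repeat. With integer solutions, and together with WL
refinement, this is the \emph{cohomological} WL algorithm of
\'O~Conghaile~\cite{OC}. Gkantzounis~\cite{Gk} recently showed that no
constant level of it decides isomorphism. His examples need level
$\Theta(\log\log n)$. This leaves the question of whether the algorithm is,
like its predecessors, exponential in the worst case.

We prove that it is not: \emph{level $O(\sqrt n\log^6 n)$ decides
isomorphism of all graphs} (Theorem~\ref{thm:main}). It is enough to solve
the equations modulo primes. So the linear lower bound of Cai, F\"urer, and
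Immerman fails by a polynomial factor, on every graph, once WL refinement is
interleaved with Gaussian elimination. Up to logarithmic factors in the
exponent, the running time is the $\exp(O(\sqrt{n\log n}))$ of Babai, Luks,
and Zemlyachenko~\cite{BL,ZKT}, which was the record from 1983 until
Babai's quasipolynomial algorithm~\cite{Ba}. Those algorithms compute with
permutation groups. Here groups, and the classification of finite simple
groups, occur only in the analysis.

The main step is a nearly linear bound in terms of the size $d$ of the
colour classes (Theorem~\ref{thm:classes}). In this setting isomorphism is
a group CSP whose variables range over permutations of $d$ points. We first
show that disjoint cosets of a $p$-group have a refutation over $\FF_p$
whose degree is bounded by the length of the orbits, regardless of the
order of the group (Section~\ref{sec:p}). We then decompose the elements of
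an arbitrary permutation group into one component for each prime, in such a
way that the value of a component at a point can be read from few values of
the element (Section~\ref{sec:coord}). Each prime takes care of its own
component, and the deletion of candidates is all the communication that the
primes need.

For general graphs we individualise about $n/d$ vertices, and the square
root comes from balancing $n/d$ against $d$. Some classes may remain much
larger than $d$, but they are governed by large alternating groups. We
restrict each of these to a polylogarithmic number of points, apply the
bound for small classes, and glue the resulting isomorphisms together. We
do not claim that the exponent $1/2$ is optimal.

\subsection*{Related Work}
We know of no published sublinear bound on the level of such a test for all
graphs. Isomorphism itself can be decided much faster by group-theoretic
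algorithms~\cite{Ba,HJ}.

The closest positive results concern CSPs. Lichter and Pago~\cite{LP}
studied affine relaxations of coset CSPs and showed that cohomological
consistency handles the disjunctions that defeat weaker relaxations. Barto,
Hadek, and Zhuk~\cite{BHZ} solved the dihedral group of order $8$ at a
higher level of the relaxation modulo $2$. Zhuk~\cite{Zh} proved that
singleton relaxations modulo primes solve every tractable CSP, at a level
linear in the size of the domain; he also reports related announcements by
other authors. A colour class of size $d$ corresponds to a domain of size
$d!$. Thus his theorem covers colour classes of bounded size, but at a
level that is exponential in $d$.

Several ingredients of our proof are adapted from earlier work. Weighted
polynomial coordinates on $p$-groups go back to Jennings~\cite{Je}. Adding
constraints along a chain of cosets, and working with trees of blocks, is
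in the spirit of Luks~\cite{Lu}. Trading individualised vertices for small
neighbourhoods is Zemlyachenko's idea~\cite{ZKT}. Dominant colours, and the
construction of automorphisms that fix all unaffected points, come from
Babai~\cite{Ba}. The gluing argument is a variant of Moore's horn filling in
simplicial groups, and it resembles arguments for FI-modules~\cite{CE}. The
results on finite groups that we quote are stated in Appendix~\ref{app}.

\section{Linear Equations and Consistency}

\subsection{Preliminaries}
Structures are finite and relational, and graphs may have coloured
vertices. Logarithms are binary, and maps are composed from right to left.
If a group $\Gamma$ acts on a set, then $\Gamma_y$ is the stabiliser of
$y$. For a set $\Gamma$ of maps, $\Gamma|_U$ is the set of their
restrictions to $U$. We regard partial maps as sets of pairs.

\subsection{The Test}
Let $V,V'$ be finite sets of the same size. Let $\CS$ be a nonempty set of
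partial injections from $V$ to $V'$ of size at most $k$ that is closed
under restriction. The system $\LL(\CS)$ has a variable $[s]$ for every
$s\in\CS$ and the equations
\begin{align}
[\emptyset]&=1,\\
\sum_{w:\;s\cup\{v\mapsto w\}\in\CS}[s\cup\{v\mapsto w\}]&=[s]
&&\text{for $s\in\CS$ with $|s|<k$ and $v\in V\setminus\dom s$.}\label{eq:marg}
\end{align}
These are among the equations of~\cite{BG17}, with the variables outside
$\CS$ set to zero. A solution $\lambda$ \emph{selects} $s$ if
$\lambda(s)=1$ and $\lambda(t)=0$ for all other $t$ with $\dom t=\dom s$.

\begin{defn}
The family $\CS$ is \emph{$k$-consistent} if for every $s\in\CS$ and every
prime $p\le|V|$, some solution of $\LL(\CS)$ over $\FF_p$ selects $s$.

A \emph{$k$-equivalence} from a structure $A$ to a structure $B$ is a
family $\CS$ of partial isomorphisms such that $\CS$ and $\CS^{-1}$ are
$k$-consistent and the following \emph{bijection property} holds. For every
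$s\in\CS$ with $|s|<k$ there is a bijection $f\colon V\to V'$ with
$s\cup\{v\mapsto f(v)\}\in\CS$ for all $v\in V$.
\end{defn}

The bijection property alone defines the WL algorithm. A union of
$k$-equivalences is a $k$-equivalence, so there is a largest one,
$\CS^k(A,B)$, unless there is none. \emph{Level $k$ of the test} starts
with all partial isomorphisms of size at most $k$. It deletes maps that
violate one of the conditions, together with their extensions, and accepts
if something survives. This takes time $n^{O(k)}$, and isomorphic
structures are accepted. The cohomological WL algorithm
\cite[Definition~6]{OC} asks for integer solutions instead. These can be
reduced modulo $p$, so our upper bounds apply to it as well.

\begin{lem}\label{lem:basic}
Let $\CS$ be $k$-consistent and $s\in\CS$.
\begin{enumerate}
\item The map $s$ extends within $\CS$ to every domain $W\supseteq\dom s$
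with $|W|\le k$.
\item The \emph{conditioned} family
$\{t\mid s\cup t\in\CS,\ |t|\le k-|s|\}$ is $(k-|s|)$-consistent. It is a
$(k-|s|)$-equivalence if $\CS$ is a $k$-equivalence.
\item Inverses and compositions of $k$-equivalences are $k$-equivalences.
\end{enumerate}
\end{lem}
\begin{proof}
In a solution that selects $s$, the extensions of $s$ to $W$ have total
value $1$. This gives (a). For (b), if $\lambda$ selects $s\cup t$, then
$t'\mapsto\lambda(s\cup t')$ is a solution that selects $t$. For (c), if
$\lambda$ selects $s$ and $\mu$ selects $t$, where $\dom t$ is the image of
$s$, then $u\mapsto\sum_{t's'=u}\lambda(s')\mu(t')$ is a solution that
selects $ts$. The bijection property is clearly inherited in (b) and (c).
\end{proof}

Consider $\FF_p$-valued functions on the set of all maps $g\colon V\to V'$.
Such a function has \emph{degree at most $k$} if it is a sum of functions
each of which depends on at most $k$ values of $g$.

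\begin{lem}\label{lem:func}
Every solution $\lambda$ of $\LL(\CS)$ over $\FF_p$ defines a linear
functional on the functions of degree at most $k$ such that
$\lambda(f)=\sum_{s\in\CS,\,\dom s=W}\lambda(s)f(s)$ whenever $f$ depends
only on $g|_W$ and $|W|\le k$.
\end{lem}
\begin{proof}
Fix $o\in V'$. The indicator functions of the partial maps that avoid the
value $o$ form a basis of the space of all functions. Those with domain
inside $W$ span the functions of $g|_W$. On each of them the displayed sum
is independent of $W$, by \eqref{eq:marg}.
\end{proof}

\section{Cosets of $p$-Groups}\label{sec:p}

A \emph{filtered algebra of length $c$} is a finite associative
$\FF_p$-algebra $\fm$ with subspaces
$\fm=\fm_1\supseteq\dots\supseteq\fm_{c+1}=0$ such that
$\fm_i\fm_j\subseteq\fm_{i+j}$. We adjoin a unit, put
$\fm_0=\FF_p\oplus\fm$, and consider the $p$-group $1+\fm$. Direct products
are filtered componentwise.

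Fix a basis of $\fm$ that contains a basis of every $\fm_w$. The coordinate
of $y-1$ that belongs to a basis vector in $\fm_w\setminus\fm_{w+1}$ has
\emph{weight} $w$. A function of $y\in1+\fm$ has \emph{weight at most $e$}
if it is a polynomial in the coordinates whose monomials have total weight
at most $e$.

A map $M$ into $\fm_0$ has \emph{order $j$} if it is a sum of terms
$f\cdot m$, where $f$ has weight at most $e$ and $m\in\fm_{j+e}$ for some
$e\ge0$. Orders add under multiplication. A map $M$ of order $j$ takes
values in $\fm_j$ and is constant modulo $\fm_{j+1}$. If a linear form
$\Lambda$ vanishes on $\fm_{i+1}$, then $\Lambda(M)$ has weight at most
$i-j$, and it is zero for $i<j$. The map $y\mapsto y$ has order $0$, so
translations of $1+\fm$ preserve weights.

For $K\le1+\fm$ let $K_w=K\cap(1+\fm_w)$. These subgroups are normal in
$K$, and $g\mapsto g-1$ embeds $K_w/K_{w+1}$ in $\fm_w/\fm_{w+1}$.

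\begin{lem}\label{lem:coord}
Let $g_i\in K_{w_i}$ for $1\le i\le t$. Suppose that for every $w$, the
$g_i$ with $w_i=w$ form a basis of $K_w/K_{w+1}$. Then every $g\in K$ is
uniquely a product $g_1^{x_1}\cdots g_t^{x_t}$ with $0\le x_i<p$, and
$x_i\in\FF_p$ is given by a function of $g$ of weight at most $w_i$.
\end{lem}
\begin{proof}
Give $x_i$ weight $w_i$. Since
$g_i^{x_i}=\sum_{e<p}\binom{x_i}{e}(g_i-1)^e$, the product $\Pi(x)$ has
order $0$ as a function of $x$. Let $\Pi_w(x)$ be obtained from it by
setting all variables of weight at least $w$ to zero. Then
\[
\Pi(x)-\Pi_w(x)\equiv\sum_{w_i=w}x_i(g_i-1)\pmod{\fm_{w+1}}.
\]
The elements $g_i-1$ in this sum are independent modulo $\fm_{w+1}$. So
each $x_i$ of weight $w$ is the value at $\Pi(x)-\Pi_w(x)$ of a linear form
that vanishes on $\fm_{w+1}$. By induction on $w$, it is a function of
$\Pi(x)$ of weight at most $w$. In particular $\Pi$ is injective, and it is
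onto because $|K|=p^t$.
\end{proof}

Eliminating one layer of the filtration after another would make the degree
of a refutation grow with each layer. The next proof avoids this by choosing
one basis for two filtrations.

\begin{lem}\label{lem:two}
Let $\fm$ have length $c$, and let $A',B'$ be disjoint cosets of subgroups
of $1+\fm$. Then there is a function $F$ on $(1+\fm)^2$ of weight at most
$c$ such that $F=1$ on $A'\times B'$ and $F(y,y)=0$ for all $y$.
\end{lem}
\begin{proof}
Let $j_0\le c$ be maximal such that some element of $A'$ is congruent to
some element of $B'$ modulo $\fm_{j_0}$. After a translation we have $A'=A$
and $B'=zB$ for subgroups $A,B$, where $Z_0:=1-z\in\fm_{j_0}$.

Let $K=A\times B$. For $1\le j\le c+1$ consider the subgroup
\[
D_j=\{(a,b)\in K\mid a-b\in\fm_j\},
\]
and put $D_{c+2}=1$. For $j\le c$, the map $(a,b)\mapsto a-b$ is a
homomorphism $D_j\to\fm_j/\fm_{j+1}$ with kernel $D_{j+1}$. For every pair
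$(j,w)$, choose representatives of a basis of the elementary abelian group
\[
(D_j\cap K_w)\big/(D_{j+1}\cap K_w)(D_j\cap K_{w+1}).
\]
List all representatives as $(a_i,b_i)$, $i\ge1$, with parameters
$(j_i,w_i)$, and let $Z_i=a_i-b_i$. By the modular law, those with $w_i=w$
form a basis of $K_w/K_{w+1}$, and for $j\le c$ those with $j_i=j$ form a
basis of $D_j/D_{j+1}$.

For every $j\le c$, the elements $Z_i$ with $j_i=j$ are independent modulo
$\fm_{j+1}$, \emph{also if we include $i=0$}. Otherwise
$Z_0\equiv-(a-b)$ modulo $\fm_{j_0+1}$ for some $(a,b)\in D_{j_0}$. Then
$a-zb=(a-b)+Z_0b\in\fm_{j_0+1}$, contrary to the choice of $j_0$.

By Lemma~\ref{lem:coord}, $(a,b)=\prod_i(a_i,b_i)^{x_i}$ on $K$, where
$x_i$ has weight at most $w_i$. Telescoping gives
\[
a-b=\sum_i\Big(\prod_{l<i}a_l^{x_l}\Big)\big(a_i^{x_i}-b_i^{x_i}\big)
\Big(\prod_{l>i}b_l^{x_l}\Big).
\]
The terms with $j_i=c+1$ vanish, and we discard these indices. For the
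others,
\[
a_i^{x_i}-b_i^{x_i}=x_i\sum_{1\le e<p}\frac1e\binom{x_i-1}{e-1}
\big((a_i-1)^e-(b_i-1)^e\big),
\]
where $(a_i-1)^e-(b_i-1)^e\in\fm_{j_i+(e-1)w_i}$. Put $x_0=1$ and
$M_0=Z_0b$. We obtain
\begin{equation}\label{eq:tel}
a-zb=\sum_{i\ge0}x_iM_i(a,b)\qquad\text{on }K,
\end{equation}
where $M_i$ has order $j_i$ and is congruent to $Z_i$ modulo
$\fm_{j_i+1}$.

Choose linear forms $\Lambda_i$ that vanish on $\fm_{j_i+1}$ and satisfy
$\Lambda_i(Z_l)=\delta_{il}$ whenever $j_l=j_i$. The matrix with entries
$\Lambda_i(M_l)$ is $1+N$, where $N_{il}$ is zero unless $j_l<j_i$, and
then has weight at most $j_i-j_l$. Hence $N$ is nilpotent, and the entry
$(i,l)$ of $(1+N)^{-1}=\sum_e(-N)^e$ has weight at most $j_i-j_l$. Applying
the $\Lambda_i$ to \eqref{eq:tel} and solving for $x_0$ yields
\[
1=\sum_l\big((1+N)^{-1}\big)_{0l}\;\Lambda_l(a-zb)\qquad\text{on }K.
\]
The right-hand side, as a polynomial in $(a,zb)$, has weight at most $j_0$
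and vanishes whenever $a=zb$. It is the required function.
\end{proof}

\begin{cor}\label{cor:ns}
Let $\fm$ be a direct product of filtered algebras of length $c$. For
$0\le j\le m$, let $y\mapsto y_j$ be the projection of $1+\fm$ to some of
the factors, and let $L_j$ be a coset in its image. Suppose that no $y$
satisfies $y_j\in L_j$ for all $j$. Then
\[
1=\sum_jf_j(y_j)\,h_j(y)\qquad\text{for all }y\in1+\fm,
\]
where $f_j$ vanishes on $L_j$ and $h_j$ has weight at most $c$. Here the
index $j$ may occur in several summands.
\end{cor}
\begin{proof}
The coset $\prod_jL_j$ is disjoint from the subgroup of all tuples
$(y_0,\dots,y_m)$. Lemma~\ref{lem:two} gives a function
$E(a_0,\dots,a_m,y)=1-F\big((a_j)_j,(y_j)_j\big)$ of weight at most $c$. It
vanishes if $a_j\in L_j$ for all $j$, and it equals $1$ if $a_j=y_j$ for
all $j$.

For each argument choose a basis of the functions of this argument that is
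adapted to the filtration by weight. For $a_j$, let it also contain a basis
of the functions that vanish on $L_j$; a filtration and a subspace always
have a common basis. Expand $E$ in products of basis elements. Only
products of total weight at most $c$ occur. Each of them has a factor that
vanishes on some $L_j$, because the remaining products are linearly
independent on $\prod_jL_j\times(1+\fm)$. Now put $a_j=y_j$.
\end{proof}

\section{Local Coordinates for Permutation Groups}\label{sec:coord}

In this section $V$ is partitioned into colour classes $V_i$ of size at
most $d$, where $d\ge2$, and $\Gamma\le\prod_i\Sym(V_i)$.

For each orbit $O$ of $\Gamma$ we fix a maximal chain of invariant
partitions from $\{O\}$ down to singletons. The blocks form a tree. The
stabiliser of an inner node induces a primitive group on its children, the
\emph{local group} of that level. For $\omega\in O$, let $\Phi(\omega)$ be
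the set of all children of proper ancestors of the leaf $\omega$.

A map $\phi$ between subgroups of $\Gamma$ is \emph{causal} if, for every
$\omega$, the action of $g$ on $\Phi(\omega)$ determines the action of
$\phi(g)$ on $\Phi(\omega)$. Compositions of causal maps are causal. As
$g|_{V_i}$ determines $\phi(g)|_{V_i}$, we may apply $\phi$ class by class
to any permutation of a union of classes that agrees on each class with
some element of the domain of $\phi$.

\begin{lem}\label{lem:solv}
There are a solvable group $\Sigma\le\Gamma$, a causal map
$\phi\colon\Gamma\to\Sigma$, and integers $c_O\ge1$ for the orbits $O$ of
$\Gamma$, with the following properties.
\begin{enumerate}
\item Let $s$ be a permutation of a union $U$ of classes that agrees with
an element of $\Gamma$ on any two classes in $U$. Then $\phi(s)=\sigma s$
for some $\sigma\in\Gamma$.
\item $\Sigma=\Gamma\cap\prod_i\Sigma|_{V_i}$.
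\item For $\omega\in O$, the action of $g\in\Gamma$ on $\Phi(\omega)$ is
determined by the values of $g$ on a fixed set of at most $c_O$ points of
$O$.
\item If $\ell_O$ is the length of the longest $\Sigma$-orbit in $O$, then
$c_O\ell_O=O(d\log^3d)$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{The subgroup.} Fix a chief series of $\Gamma$. Let $T$ be a simple
direct factor of a non-Abelian chief factor $F=N/M$. If $T\cong A_a$ with
$a\ge7$, let $X_T$ be the set of linear orders of the natural $a$-element
$T$-set, up to swapping the first two elements. Otherwise let $X_T$ be the
set of Sylow $2$-subgroups of $T$. In both cases $T$ is transitive on
$X_T$, with solvable stabilisers by the Odd Order Theorem. The group
$\Gamma$ acts on the disjoint union of all $X_T$ by conjugation.

Choose $o_T\in X_T$ for every $T$, and let $\Sigma$ be the stabiliser of
the set of all $o_T$. For each non-Abelian $N/M$, the group
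$(\Sigma\cap N)/(\Sigma\cap M)$ embeds in the product of the stabilisers of
the $o_T$ in $T$. So $\Sigma$ is solvable. For $g\in\Gamma$, let $x_T(g)$
be the unique element of $X_T$ of the form $g\,o_{T'}$.

\emph{Reading $x_T$.} If two normal subgroups of a group map onto a perfect
group, then so does their commutator, and hence their intersection. So
there is a least normal subgroup $E_T$ of $N$ whose image in $F$ is $T$. A
normal subgroup of $E_T$ that is not contained in $M$ maps onto $T$, and so
does the intersection of its $N$-conjugates. Thus every proper normal
subgroup of $E_T$ lies in $M$. In particular $E_T$ is perfect.

Say that $T$ is \emph{seen} from $\omega$ if $E_T$ moves an element of
$\Phi(\omega)$. We claim that in this case every $u\in\Gamma$ that fixes
$\Phi(\omega)$ pointwise normalises and centralises $T$. Let $y$ be the
highest ancestor of $\omega$ with a child that is moved by $E_T$. Then
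$E_T$ fixes $y$ and induces a nontrivial perfect group $\bar E$ on its
children. The kernel $E_0$ of this action lies in $M$. The conjugate
$uE_Tu^{-1}=E_{T'}$ also fixes $y$ and induces $\bar E$. If $T'\ne T$, then
$[E_T,E_{T'}]\le E_T\cap M$ maps onto $\bar E$, which gives the
contradiction $E_T=E_0(E_T\cap M)\le M$. Hence $T'=T$ and
$[u,E_T]\le E_0\le M$, as claimed.

It follows that the action of $g$ on $\Phi(\omega)$ determines $x_T(g)$ for
all $T$ seen from $g\omega$. Every $T$ is seen from some point, so (b)
holds.

\emph{The map.} For $x\in X_T$ choose $\sigma_x\in E_T$ with
$\sigma_xx=o_T$. For each non-Abelian chief factor $F=N/M$ let
\[
\phi_F(g)=\Big(\prod_T\sigma_{x_T(g)}\Big)g,
\]
where $T$ runs through the simple factors of $F$ in a fixed order. Then
$\phi_F(g)$ permutes the points $o_T$ of $F$, and it acts as $g$ does on
all higher chief factors. Applying the maps $\phi_F$ from the top of the
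series to the bottom gives $\phi\colon\Gamma\to\Sigma$.

Since $E_T$ is normal in $N$, the same factors $T$ of $F$ are seen from all
points of an $N$-orbit. When we apply the product to $\Phi(g\omega)$, the
terms for unseen $T$ therefore act trivially, and the other terms are
determined by $g$ on $\Phi(\omega)$. So $\phi_F$ is causal.

Let $s$ be as in (a). Each class of $U$ on which $E_T$ acts nontrivially
determines a value $x_T(s)$, and any two such classes give the same value.
If there is no such class, choose $x_T(s)$ arbitrarily. Then
$\phi_F(s)=\big(\prod_T\sigma_{x_T(s)}\big)s$, and this permutation again
satisfies the hypothesis of (a). Iterating proves (a).

\emph{The cost.} A local group $L$ has a base of size at most $\log|L|$.
Choosing one point in each block of such a base, at every level above
$\omega$, proves (c) with $c_O=1+\sum_L\lfloor\log|L|\rfloor$. Let $a$ be
the largest alternating degree of a local group of $O$ that is a Cameron
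group, and $a=0$ if there is none. The degrees of the local groups multiply
to $|O|$, so Fact~\ref{fact:cam} gives
\[
c_O=O(a\log d+\log^2d).
\]
Let $C_1$ be a large constant. If $a<C_1\log^2d$, then (d) follows from
$\ell_O\le d$. Otherwise it suffices to show that $\ell_O\le2d/a$.

Take the highest level with alternating degree $a$, a node $y$ of this
level, and its local group $L$, with socle $A_a^r$. Let $K$ be the kernel
of the action of $\Gamma$ on the nodes of this level. No higher local group
has a section $A_a$, so $\Gamma/K$ has none. Hence $K$ moves a child of
$y$. Let $N$ be the last term of the chief series such that $K\cap N$ moves
a child of $y$, and let $M$ be the next term. Then
$(K\cap N)/(K\cap M)\cong N/M$ maps onto a nontrivial normal subgroup of
$L$, which contains the socle. So $N/M$ is non-Abelian, its image is
exactly the socle, and the map is $\Gamma_y$-equivariant.

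The group $\Sigma_y$ permutes the points $o_T$, and $o_T$ has a stabiliser
of order $2$ in $\operatorname{Aut}(A_a)$. Since $L$ acts faithfully on its
socle, the image of $\Sigma_y$ in $L$ has order at most
$2^rr!\le2a^{r-1}$; here we use $2r\le2\log d\le a$. The node $y$ has at
least $a^r$ children and was arbitrary within its level. Thus
$\ell_O\le2|O|/a$.
\end{proof}

For every prime $p$ dividing $|\Sigma|$ we fix a Sylow $p$-subgroup $P_p$
and a Hall $p'$-subgroup $Q_p$ of $\Sigma$. Note that $p\le d$. Each
$g\in\Sigma$ is uniquely a product $xv$ with $x\in Q_p$ and $v\in P_p$. We
let $\pi_p(g)=v$.

\begin{lem}\label{lem:hall}
The maps $\pi_p$ are causal. Let $U$ be a union of classes and
$t\in\prod_{V_i\subseteq U}\Sigma|_{V_i}$. If $\pi_p(t)\in P_p|_U$ for all
$p$, then $t\in\Sigma|_U$.
\end{lem}
\begin{proof}
Suppose that $xv$ and $x'v'$ agree on $\Phi(\omega)$. We descend from the
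root to $\omega$. If $v$ and $v'$ map an ancestor $y$ to the same node $z$,
then $x'^{-1}x\in Q_p$ and $v'v^{-1}\in P_p$ both fix $z$ and induce the
same permutation of its children. The order of this permutation is a power
of $p$ and is prime to $p$, so it is trivial. Hence $v$ and $v'$ agree on
the children of $y$. This proves causality.

If $\pi_p(g)$ and $\pi_p(h)$ agree on $V_i$ for all $p$, then
$gh^{-1}|_{V_i}$ lies in every $Q_p|_{V_i}$, so it is trivial. Thus
$g\mapsto(\pi_p(g))_p$ is injective on each class, and by counting it is a
bijection $\Sigma\to\prod_pP_p$. Choose $h\in\Sigma$ with
$\pi_p(h)|_U=\pi_p(t)$ for all $p$. Then $h$ agrees with $t$ on every class
in $U$.
\end{proof}

\section{Upper Bounds for Small Colour Classes}

In this section we prove the first of our two main results.

\begin{theo}\label{thm:classes}
There is a constant $C$ with the following property. Let $\rho,d\ge2$. Let
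$A,B$ be coloured structures of arity at most $\rho$ in which corresponding
colour classes have the same size, which is at most $d$. If there is a
$k$-consistent family of partial isomorphisms from $A$ to $B$ with
$k\ge C(\rho d+d\log^3d)$, then $A$ and $B$ are isomorphic.
\end{theo}

Call a union of at most $\rho$ colour classes a \emph{$\rho$-set}. A group
$\Gamma\le\prod_i\Sym(V_i)$ is \emph{$\rho$-closed} if it contains every
permutation $g$ with $g|_U\in\Gamma|_U$ for all $\rho$-sets $U$. Let $k$ be
as in the theorem.

\begin{lem}\label{lem:double}
Let $\Gamma$ be $\rho$-closed, and let $\CS$ be a $k$-consistent family of
partial injections from $V$ to $V$. Suppose that every member of $\CS$
whose domain is a $\rho$-set extends to an element of $\Gamma$. Then so
does every member whose domain is a $2\rho$-set.
\end{lem}
\begin{proof}
Let $s\in\CS$ have a $2\rho$-set $U$ as its domain. Take $\Sigma$ and
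$\phi$ from Lemma~\ref{lem:solv}. We show that
$\pi_p(\phi(s))\in P_p|_U$ for every $p$. Then $\phi(s)\in\Sigma|_U$ by
Lemma~\ref{lem:hall}, and $s\in\Gamma|_U$ by Lemma~\ref{lem:solv}(a).

Fix $p$, write $P=P_p$ and $\psi=\pi_p\phi$, and suppose that
$\psi(s)\notin P|_U$. Let $U_1,\dots,U_m$ be the $\rho$-sets. The
permutations $g$ with $g|_{U_j}\in P|_{U_j}$ for all $j$ form a $p$-group.
It contains $P$, and it lies in $\Sigma$ by $\rho$-closure and
Lemma~\ref{lem:solv}(b). So it equals $P$. Hence the coset constraints
\begin{equation}\label{eq:csp}
y|_U=\psi(s),\qquad y|_{U_j}\in P|_{U_j}\quad(1\le j\le m)
\end{equation}
have no common solution.

For an orbit $O$ of $\Gamma$, let $W_0=\FF_p^O$ and let $W_{t+1}$ be the
span of the $(x-1)W_t$ for $x\in P$. The module $W_0$ is a direct sum of
$P$-modules of dimension at most $\ell_O$, and $P$ is a $p$-group. Thus
$W_{\ell_O}=0$. Define a filtered algebra $\fm^O$ by
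\[
\fm^O_w=\{X\in\operatorname{End}(W_0)\mid
XW_t\subseteq W_{t+\lceil w/c_O\rceil}\text{ for all }t\}\qquad(w\ge1).
\]
All its coordinates have weight at least $c_O$, and $\fm^O_w=0$ for
$w>c_O\ell_O$. So $\fm=\prod_O\fm^O$ has length $c=O(d\log^3d)$.
Permutation matrices embed $P|_O$ in $1+\fm^O$. Corollary~\ref{cor:ns},
applied to \eqref{eq:csp}, gives an identity
\begin{equation}\label{eq:id}
1=\sum_jf_j(y)h_j(y)\qquad\text{on }1+\fm.
\end{equation}
Each $f_j$ depends only on the orbits in one of the constraints and
vanishes when that constraint holds. Each $h_j$ has weight at most $c$.

We substitute $\psi(g)$ for $y$. For $g\in\Gamma$, a coordinate of the
matrix of $\psi(g)|_O$ is a sum, over $\omega\in O$, of functions of
$\psi(g)(\omega)$. By causality and Lemma~\ref{lem:solv}(c), each summand
depends on at most $c_O$ values of $g|_O$. Extend the summands arbitrarily
to all possible values at these points. We obtain a map $Y$ from all
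functions $g\colon V\to V$ to $1+\fm$. Its $O$-component depends only on
$g|_O$, has coordinates of degree at most $c_O$, and equals $\psi(g)|_O$ if
$g|_O\in\Gamma|_O$. In particular, $h_j(Y(g))$ has degree at most $c$.

Let $\chi(g)$ be the indicator of $g|_U=s$, and let $\lambda$ be a solution
of $\LL(\CS)$ over $\FF_p$ that selects $s$. Multiply \eqref{eq:id} by
$\chi$ and apply the functional of Lemma~\ref{lem:func}. This is possible
because $k\ge3\rho d+c$, and it gives
\[
1=\lambda(\chi)=\sum_j\lambda\big(\chi\cdot f_j(Y)\cdot h_j(Y)\big).
\]
For the first constraint of \eqref{eq:csp}, the function $\chi f_j(Y)$ is
identically zero. For the constraint on $U_j$, the function $f_j(Y)$
vanishes on every member of $\CS$ whose domain contains $U_j$, because the
restriction of such a member to $U_j$ lies in $\Gamma|_{U_j}$. So the
right-hand side is $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
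Let $\CS$ be the given family, and let $U_1,\dots,U_m$ be the $\rho$-sets
of $A$. Let $C_j$ be the set of colour-preserving bijections from $A$ to
$B$ that are partial isomorphisms on each of $U_1,\dots,U_j$. We show by
induction that every $s\in\CS$ whose domain is a $2\rho$-set extends to an
element of $C_j$. This is clear for $j=0$.

Assume it for $j$. A member of $\CS$ whose domain is a $\rho$-set $U$
extends within $\CS$ to $U\cup U_{j+1}$, and then to some $g\in C_j$. This
$g$ lies in $C_{j+1}$. In particular, $C_{j+1}$ is nonempty. So it is a
coset $g_0\Gamma$, where $\Gamma$ consists of the colour-preserving
permutations of $A$ that are automorphisms on $U_1,\dots,U_{j+1}$. This
group is $\rho$-closed. Lemma~\ref{lem:double}, applied to $g_0^{-1}\CS$,
completes the step.

It follows that $C_m$ is nonempty, and its elements are isomorphisms.
\end{proof}

\section{Upper Bounds for All Graphs}

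\begin{theo}\label{thm:main}
There is a constant $C$ such that for all $n\ge2$ and
$k\ge C\sqrt n\log^6n$, two $n$-vertex graphs $G,H$ are isomorphic if and
only if there is a $k$-equivalence from $G$ to $H$.
\end{theo}

Suppose that there is such a $k$-equivalence. For $k\ge n$ it contains an
isomorphism, so by increasing $C$ we may assume that $n$ is large. Let
\[
\ell=\log n,\qquad d=\lceil\sqrt n\,\rceil,\qquad w=\lceil\ell^5\rceil.
\]

\subsection{Individualisation}
We call the members of $\CS^k(G',H')$, for $G',H'\in\{G,H\}$,
\emph{admissible}. They are closed under inversion and composition by
Lemma~\ref{lem:basic}. Two tuples have the same \emph{type} if an
admissible map takes one to the other. By the bijection property, the
number of ways to extend a tuple to a given type depends only on its own
type. For a tuple $W$, the \emph{$W$-class} of a vertex $v$ consists of all
$v'$ such that $Wv$ and $Wv'$ have the same type.

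We build a tuple $R$ in $G$, starting with the empty one. Suppose that for
some $W$ of length at most $w$ there are at least $d$ vertices whose
$RW$-class has at most half the size of their $R$-class. Then we append $W$
to $R$, and repeat. The sum over all $v$ of the logarithm of the size of
the $R$-class of $v$ is at most $n\ell$, and it drops by at least $d$ in
each step. So the process stops with $|R|=O(\sqrt n\,\ell^6)\le k/2$.

Choose a tuple of the same type in $H$ and condition all four families on
these tuples. From now on, admissibility and types refer to the conditioned
families. A \emph{class} is a $W$-class for the empty tuple $W$. Let $B(W)$
be the set of vertices whose $W$-class has at most half the size of their
class. Then
\begin{equation}\label{eq:stable}
|B(W)|<d\qquad\text{for all tuples $W$ of length at most $w$.}
\end{equation}
All admissible maps used below have size $O(\sqrt n\,\ell^5)$. So we can
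freely extend them, compose them, and condition on them.
Theorem~\ref{thm:classes} then remains available for colour classes of size
at most $d$ and arity at most $w+1$.

\subsection{Small Components}
Let $u,v$ lie in classes $X,Y$. Then $v\in B(u)$ if and only if the type of
$(u,v)$ covers at most half of $X\times Y$. So this relation is symmetric.
On distinct vertices it defines the \emph{minority graph}, whose degree is
less than $d$. Distances in this graph are preserved by admissible maps,
since these extend along paths. Hence the set $V_*$ of vertices of $G$ in
minority components with more than $d$ vertices is a union of classes. Let
$V_*'$ be the corresponding set in $H$.

\begin{lem}\label{lem:comp}
\begin{enumerate}
\item If there is a class-preserving isomorphism $G[V_*]\to H[V_*']$, then
$G$ and $H$ are isomorphic.
\item For every class $X\subseteq V_*$ there is a class $Y\subseteq V_*$
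such that $|B(y)\cap X|>|X|/(2d)$ for all $y\in Y$.
\item For every class $X\subseteq V_*$ there is a tuple $W$ of length
$O(d\ell)$ such that all $W$-classes in $X$ have size less than $d$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) An admissible map $u\mapsto u'$ with $u\notin V_*$ extends to a
class-preserving isomorphism between the subgraphs induced on the minority
components of $u$ and $u'$. By the bijection property, each isomorphism
type of small component occurs equally often in $G$ and in $H$. So we can
match the small components. A pair of vertices from different components
has the unique type that covers more than half of the product of their
classes. Its adjacency is thus determined by the two classes, and the
isomorphisms fit together.

(b) A class of size $1$ is isolated in the minority graph. So $|X|\ge2$ and
$\nu:=\max_y|B(y)\cap X|\ge1$. The maximum is attained on a class
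$Y\subseteq V_*$. Suppose that $|X|\ge2d\nu$.

Let $D_t(y)$ be the set of vertices of $X$ at distance at most $t$ from $y$
in the minority graph. It is a union of $y$-classes. We have
$|D_0(y)|\le\nu$. If $|D_t(y)|\le\nu$ for all $y$, then
$|D_{t+1}(y)|\le d\nu\le|X|/2$. Thus $D_{t+1}(y)\subseteq B(y)$, and again
$|D_{t+1}(y)|\le\nu$.

It follows that at least two components meet $X$. They all contain the same
number of vertices of any given class. So the component of $u\in X$
contains at most half of every class. It is a union of $u$-classes, hence a
subset of $B(u)$. By \eqref{eq:stable}, this contradicts $X\subseteq V_*$.

(c) Each $u\in X$ lies in $B(y)$ for more than a $1/(2d)$ fraction of the
$y\in Y$. A random tuple $W$ of $\lceil2d\ln n\rceil$ vertices from $Y$
therefore satisfies $X\subseteq\bigcup_{y\in W}B(y)$ with positive
probability. Then every $W$-class in $X$ lies inside one of these sets
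$B(y)$.
\end{proof}

\subsection{Large Classes}
A class $X\subseteq V_*$ is \emph{large} if $|X|\ge d$. We show that its
vertices can be labelled by subsets of a small and highly symmetric set.

Take $Y$ as in Lemma~\ref{lem:comp}(b). Let $\Gamma$ be the group of all
permutations of $X\cup Y$ that preserve the types of $(w+1)$-tuples.
\emph{Its orbits on $(w+1)$-tuples are exactly the types.} To see this,
take an admissible map between two such tuples. Extend it to the tuples
that Lemma~\ref{lem:comp}(c) provides for $X$ and $Y$, and condition on the
result. Now apply Theorem~\ref{thm:classes} to $X\cup Y$, with the types as
relations and the refined classes as colours.

Let $L$ be the primitive group that $\Gamma$ induces on a system of maximal
blocks in $X$. If $L$ had a base of size at most $w$, then one vertex from
each block of the base would give a tuple $W$ with $X\subseteq B(W)$. This
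contradicts \eqref{eq:stable}, so $\log|L|>w$. By Fact~\ref{fact:cam}, $L$
is a Cameron group with parameters $a\ge\ell^4/2$, $r\le\ell$, and
$j\le a/2$. Thus $\Gamma$ acts on a set $I_X$ of \emph{indices}, which is
divided into $r$ \emph{parts} of size $a$. The block of $v\in X$
corresponds to a set $\beta(v)\subseteq I_X$ with $j$ elements in each
part.

We claim that
\begin{equation}\label{eq:index}
|I_X|\le4d.
\end{equation}
If $r\ge2$, then $ra\le2a^{r/2}\le2\sqrt n$. Suppose that $r=1$ and $a>4d$.
Then $\binom a2>n$, so $j=1$. For $y\in Y$, the stabiliser $\Gamma_y$ has
index at most $n$. By Fact~\ref{fact:JL}, it is transitive on some $a-1$ or
$a$ of the blocks. Its orbits in these blocks have more than $d$ elements,
so they avoid $B(y)$. Hence $|B(y)\cap X|\le|X|/a$, contrary to the choice
of $Y$. This proves \eqref{eq:index}.

Since $2j\le a$, every index is the only element of
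$\beta(u)\cap\beta(u')$ for some pair $(u,u')$, which \emph{names} it.
Naming an index, naming the same index, naming indices in the same part,
and naming an element of $\beta(v)$ are $\Gamma$-invariant relations of
arity at most $4$. So they are unions of types. They therefore define
indices and parts in $H$ as well, and they are preserved by admissible
maps.

We now call a partial map on vertices and indices admissible if it is
induced by an admissible map on vertices. A map of size $m$ is induced by
one of size at most $2m$. So the extended notion is still closed under
restriction, extension, inversion, and composition.

For a set $\CX$ of at most $\ell+2$ large classes, let $\Gamma(\CX)$ be the
group of admissible permutations of $\bigcup_{X\in\CX}I_X$; we use
\eqref{eq:index} here. Its orbits on $6$-tuples from $I_X$ are those of the
group $\Gamma$ above. So the stabiliser of a part $T$ is $6$-transitive on
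$T$ and induces at least $\Alt(T)$. The subgroup $\Gamma^0$ that stabilises
all parts also induces at least $\Alt(T)$, since it is normal and the
quotient embeds in a product of symmetric groups of degree at most $\ell$.
Hence $\Lambda(\CX)=[\Gamma^0,\Gamma^0]$ is a subdirect product of the
groups $\Alt(T)$. By Fact~\ref{fact:std}, it is a product of full diagonal
subgroups.

Call two parts \emph{linked} if they lie in the same diagonal. This does
not depend on $\CX$. Indeed, $\Lambda(\CX)$ is the least normal subgroup of
$\Gamma(\CX)$ whose quotient has no alternating composition factor of
degree greater than $\ell$, and restriction to fewer classes is surjective.
Linked parts have a unique $\Lambda(\CX)$-equivariant bijection between
them, and $\Gamma(\CX)$ permutes these bijections. Distinct parts $T,T'$ of
the same $I_X$ are not linked, because $T\times T'$ lies in a single orbit.

Fix a maximal set $\CX_*$ of large classes such that no two of their parts
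are linked, and let $I=\bigcup_{X\in\CX_*}I_X$. It has at most
$\sqrt n\,\ell$ parts. For any $\ell+2$ classes from $\CX_*$, the group of
admissible permutations of their indices contains the full product of the
groups $\Alt(T)$.

\begin{lem}\label{lem:supp}
Every $v\in V_*$ has a \emph{support} $\supp(v)\subseteq I$ of size at most
$\ell$ such that the following holds.
\begin{enumerate}
\item Admissible maps preserve supports. In particular, supports are also
defined in $H$.
\item For every class $X\subseteq V_*$ and every $S\subseteq I$, fewer than
$d$ vertices of $X$ have support $S$.
\item Let $W\subseteq I$ have size $O(\sqrt n\,\ell^4)$ and omit at least
two indices of each part. Then every injection $\tau\colon W\to I$ that
maps each index into its own part is admissible. If $\supp(v)\subseteq W$
and $\tau$ fixes $\supp(v)$ pointwise, then $\tau\cup\{v\mapsto v\}$ is
admissible.
\end{enumerate}
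\end{lem}
\begin{proof}
Let $T$ be a part of $I_X$, where $X\in\CX_*$. Consider the
$\pi\in\Alt(T)$ that are admissible when extended by the identity on
$(I_X\setminus T)\cup\{v\}$. They form a subgroup of index at most $n$ in
$\Alt(T)$. By Fact~\ref{fact:JL}, there is a unique $S_T\subseteq T$ of
size at most $\ell$ such that this subgroup contains $\Alt(T\setminus S_T)$
and stabilises $S_T$. Let $\supp(v)=\bigcup_TS_T$. Conjugating by
admissible maps gives (a).

If $|\supp(v)|>\ell$, choose at most $\ell+1$ parts with
$\sum|S_T|>\ell$. The sets $S_T$ in these parts can be moved independently.
So there would be at least $\prod\binom{|T|}{|S_T|}>n$ vertices with
different supports, which is impossible.

For (b) we may assume that $X$ is large. Some part $T'$ of $I_X$ is equal
or linked to a part $T$ of $I$. If $v\in X$ had $S_T=\emptyset$, then
admissible maps that fix $v$ would induce all of $\Alt(T)$, and hence all
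of $\Alt(T')$. But they preserve $\beta(v)\cap T'$, a nonempty proper
subset of $T'$. So all supports in $X$ are nonempty. A nonempty support $S$
can be moved to a different one, which belongs to equally many vertices of
$X$. Thus the vertices with support $S$ make up at most half of $X$. They
form a union of $W$-classes, where $W$ consists of at most $2\ell$ vertices
naming $S$. Now (b) follows from \eqref{eq:stable}.

For (c), fix $v$ and a part $T\subseteq I_X$, and let
$A=\Alt(T\setminus S_T)$. We prove the following statement by induction on
the size of $W\subseteq I\setminus T$.
\begin{quote}
$(*)$ For all $X'\in\CX_*$ and $\pi\in A$, the extension of $\pi$ by the
identity on the rest of $I_X\cup I_{X'}\cup W\cup\{v\}$ is admissible.
\end{quote}
Let $W=\emptyset$. The $\pi\in\Alt(T)$ with this property form a subgroup
of index at most $n$. By Fact~\ref{fact:JL}, it meets $A$ nontrivially. It
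is normalised by $A$, because every element of $A$ extends to a member of
$\Gamma(\{X,X'\})$ that is admissible together with $v\mapsto v$. As $A$ is
simple, the subgroup contains $A$.

Suppose that we add an index of $I_{X''}$ to $W$. Let $\pi_1,\pi_2\in A$.
Apply $(*)$ to $\pi_1$ and $X'$, and to $\pi_2$ and $X''$. Extend both maps
to admissible permutations of $I_X\cup I_{X'}\cup I_{X''}\cup W\cup\{v\}$.
Their commutator acts as $[\pi_1,\pi_2]$ on $T$ and trivially everywhere
else. Commutators generate $A$, so $(*)$ follows.

The same proof works without $v$, with $A=\Alt(T)$. To obtain (c), apply
$(*)$ to one part after another, each time fixing the current positions of
the indices in the other parts. The two omitted indices allow us to choose
even permutations.
\end{proof}

\subsection{Gluing}
Let $q=\lceil\ell\rceil+8$ and $m_0=\lfloor2\ell\rfloor$. Choose a set
$J\subseteq I$ with $q(1+2+\dots+m_0)=O(\ell^3)$ indices in each part. Then
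$|J|=O(\sqrt n\,\ell^4)$.

Take an admissible map $\theta_0$ from $G$ to $H$ with domain $J$. Extend
it to a bijection $\theta$ from $I$ to the corresponding set of indices of
$H$ that maps parts to parts. For every $S\subseteq I$ with $|S|\le m_0$,
the restriction of $\theta$ to $J\cup S$ is admissible. Indeed, $\theta_0$
has an admissible extension with image $\theta(J\cup S)$, and we can
correct it by Lemma~\ref{lem:supp}(c). We use $\theta$ to identify the two
sets of indices.

For $S\subseteq I$, let $V_S$ and $V_S'$ be the sets of vertices of $V_*$
and $V'_*$ whose support is contained in $S$. An \emph{$S$-isomorphism} is
an isomorphism $G[V_S]\to H[V_S']$ that preserves classes and supports.

\begin{lem}\label{lem:local}
Let $S\subseteq I$ with $|S|\le m_0$.
\begin{enumerate}
\item There is a $(J\cup S)$-isomorphism.
\item Let $s\in S$, and let $Q\subseteq J\setminus\{s\}$ consist of $q$
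indices from the part of $s$. Then there are a permutation $\pi$ of
$Q\cup\{s\}$ with $\pi(s)\in Q$ and a class-preserving automorphism
$\gamma$ of $G[V_{J\cup S}]$ such that $\supp(\gamma v)=\pi(\supp(v))$ for
all $v$, and $\gamma v=v$ whenever $\supp(v)$ is disjoint from
$Q\cup\{s\}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Condition on an admissible map that induces $\theta$ on $J\cup S$.
Colour each vertex of $V_{J\cup S}$ and $V'_{J\cup S}$ by its class and its
support. The conditioned family preserves these colours. Corresponding
colour classes have the same size by the bijection property, and this size
is less than $d$ by Lemma~\ref{lem:supp}(b). Apply
Theorem~\ref{thm:classes}.

(b) Let $K$ be the group of pairs $(\gamma,\pi)$, where
$\pi\in\Alt(Q\cup\{s\})$ and $\gamma$ is a class-preserving automorphism of
$G[V_{J\cup S}]$ that acts on supports as $\pi$ does. It is a permutation
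group on $V_{J\cup S}\cup Q\cup\{s\}$. By Lemma~\ref{lem:supp}(c), every
such $\pi$, extended by the identity on the rest of $J\cup S$, is
admissible. Conditioning on it as in (a) shows that $K$ maps onto
$\Alt(Q\cup\{s\})$. If $\supp(v)$ is disjoint from $Q\cup\{s\}$, we may
also condition on $v\mapsto v$ and give $v$ a colour of its own. So $K_v$
maps onto $\Alt(Q\cup\{s\})$ as well. By Fact~\ref{fact:usl}, so does the
pointwise stabiliser of all these $v$.
\end{proof}

The isomorphisms in (a) have been obtained independently of each other. We
use the automorphisms in (b) to make them agree, giving up a few indices of
$J$ in each round.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $J=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_{m_0}=\emptyset$ such
that $Z_m\setminus Z_{m+1}$ has $(m+1)q$ indices in each part. We prove the
following claim by induction on $m$.
\begin{quote}
There are $(S\cup Z_m)$-isomorphisms $\psi_S$, for all
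$S\subseteq I\setminus Z_m$ with $|S|\le m$, such that $\psi_S$ extends
$\psi_{S'}$ whenever $S'\subseteq S$.
\end{quote}
The case $m=0$ is Lemma~\ref{lem:local}(a).

For the step from $m$ to $m+1$, let $S\subseteq I\setminus Z_{m+1}$ with
$|S|\le m+1$. If $|S\setminus Z_m|\le m$, we let the new map $\psi'_S$ be
the restriction of $\psi_{S\setminus Z_m}$. These maps are compatible with
each other.

Otherwise $S=\{s_1,\dots,s_{m+1}\}$ is disjoint from $Z_m$. Write
$S_i=S\setminus\{s_i\}$. Choose disjoint $q$-element sets
$Q_i\subseteq Z_m\setminus Z_{m+1}$, with $Q_i$ in the part of $s_i$. Put
$Y_i=Z_m\setminus(Q_1\cup\dots\cup Q_i)$. We construct
$(S\cup Y_i)$-isomorphisms $\chi_i$ such that
\begin{equation}\label{eq:faces}
\chi_i=\psi_{S_h}\quad\text{on }V_{S_h\cup Y_i}\qquad\text{for all }h\le i.
\end{equation}
We obtain $\chi_0$ by restricting an isomorphism from
Lemma~\ref{lem:local}(a).

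Given $\chi_{i-1}$, consider the automorphism
$\varepsilon=\chi_{i-1}^{-1}\psi_{S_i}$ of $G[V_{S_i\cup Y_{i-1}}]$. It
preserves classes and supports. For $h<i$ it is the identity on
$V_{(S_i\cap S_h)\cup Y_{i-1}}$, because both of its factors come from
$\psi_{S_i\cap S_h}$ on this set. Take $\gamma$ from
Lemma~\ref{lem:local}(b) for $s_i$ and $Q_i$. It maps $V_{S\cup Y_i}$ onto
a set of the form $V_{S'}$ with $S'\subseteq S_i\cup Y_{i-1}$, and this set
is invariant under $\varepsilon$. Therefore
\[
\chi_i=\chi_{i-1}\,\gamma^{-1}\varepsilon\,\gamma
\]
is an $(S\cup Y_i)$-isomorphism. On $V_{S_i\cup Y_i}$ the map $\gamma$ is
the identity, so there $\chi_i=\chi_{i-1}\varepsilon=\psi_{S_i}$. For
$h<i$, it maps $V_{S_h\cup Y_i}$ into $V_{(S_i\cap S_h)\cup Y_{i-1}}$, so
$\chi_i=\chi_{i-1}$ on $V_{S_h\cup Y_i}$. This proves \eqref{eq:faces}.

Let $\psi'_S$ be the restriction of $\chi_{m+1}$ to $V_{S\cup Z_{m+1}}$. By
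\eqref{eq:faces} it extends $\psi'_{S'}$ for all $S'\subsetneq S$. This
completes the induction.

For $m=m_0$, define $\psi(v)=\psi_{\supp(v)}(v)$. This is a
class-preserving bijection $V_*\to V_*'$. The supports of any two vertices
have a union $S$ of size at most $m_0$, and $\psi$ agrees with $\psi_S$ on
both. Hence $\psi$ is an isomorphism $G[V_*]\to H[V_*']$. By
Lemma~\ref{lem:comp}(a), the graphs $G$ and $H$ are isomorphic.

Conversely, the restrictions of an isomorphism form a $k$-equivalence.
\end{proof}

\appendix
\section{Facts on Finite Groups}\label{app}

A \emph{Cameron group} is a primitive group $L$ with
$A_a^r\le L\le S_a\wr S_r$ that acts on $r$-tuples of $j$-element subsets
of an $a$-element set, where $a\ge5$ and $1\le j\le a/2$. We call $a$ its
\emph{alternating degree}. Its degree is $t=\binom aj^r\ge a^r$, so
$\log|L|\le a\log t+\log^2t$. Its socle $A_a^r$ is its unique minimal
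normal subgroup and has trivial centraliser.

\begin{fact}[Cameron; Mar\'oti {\cite[Theorem 1.1]{Ma}}]\label{fact:cam}
There is a constant $C_0$ such that every primitive group $L$ of degree
$t\ge2$ is a Cameron group or satisfies $\log|L|\le C_0\log^2t$.
\end{fact}

\begin{fact}[Jordan, Liebeck {\cite[Theorem 5.2A]{DM}}]\label{fact:JL}
Let $|T|=a\ge10$ and $1\le m\le a/4$. If $K\le\Alt(T)$ has index less than
$\binom am$, then there is a unique $S\subseteq T$ with $|S|<m$ such that
$K$ contains $\Alt(T\setminus S)$ and stabilises $S$ setwise.
\end{fact}

\begin{fact}[Unaffected Stabilizers Theorem {\cite[Theorem 6]{Ba}}]\label{fact:usl}
Let $K$ be a permutation group of degree $N$, and let $K\to A_m$ be a
surjective homomorphism, where $m>\max\{8,2+\log N\}$. Let $U$ be the set
of points whose stabiliser maps onto $A_m$. Then the pointwise stabiliser
of $U$ maps onto $A_m$.
\end{fact}

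\begin{fact}[Standard; see \cite{Ca,DM,Ro}]\label{fact:std}
Groups of odd order are solvable (Feit and Thompson). Finite solvable
groups have Hall $p'$-subgroups (Hall). A finite $6$-transitive group
contains the alternating group. A subdirect product of finitely many
non-Abelian simple groups is a direct product of full diagonal subgroups,
one for each block of a partition of the factors (Scott).
\end{fact}

\end{document}
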